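\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{fact}[theorem]{Fact}
\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\pE}{\widetilde{\mathbb E}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\He}{\mathrm{He}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\SSV}{\mathsf{SSV}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}

\title{Sharp SoS Certificates for Sparse Singular Values:\\ Sparsity, Accuracy, and Running Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
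Let $M$ be a $d\times n$ Gaussian matrix with $n\ge d$. We give a polynomial-time algorithm certifying that
\[
\|Mu\|^2/n=O\big(\sqrt\eta+(\eta^2d^2/n)^{1/4}+d/n\big)
\]
for every unit vector $u$ with at most $\eta n$ nonzero entries. The bound is $o(1)$ once $\eta=o(1)$ and $n=\omega(\eta^2d^2+d)$. This removes the factor $d^\epsilon$, and all logarithmic factors, from a theorem of Diakonikolas, Hopkins, Pensia and Tiegel.

More generally, we give a tradeoff among sparsity, dimensions, certified value and sum-of-squares (SoS) degree. For $\eta\ge\sqrt{\ell/n}$, we match our degree-$O(\ell)$ certificates with a lower bound against degree-$\ell$ polynomials. The match is up to constants, except in narrow windows of $n$ where we lose $\log^{1/4}n$. We deduce polynomial-time robust covariance estimators for subgaussian data that meet the known low-degree bounds, including at errors far below $\sqrt\eta$. We also deduce a tradeoff among dimension, distortion and running time for random subspaces, answering a question of the same authors.
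\end{abstract}

\section{Introduction}

Let $M\in\R^{d\times n}$ have columns $x_1,\dots,x_n$. For $\eta\in(0,1]$, its \emph{$\eta$-sparse singular value} $\SSV_\eta(M)$ is the largest value of $\|Mu\|$ over unit vectors $u$ with at most $\eta n$ nonzero entries. Equivalently,
\[
\SSV_\eta(M)^2=\max_{|S|\le\eta n}\ \max_{\|v\|=1}\ \sum_{i\in S}\ip{x_i,v}^2 .
\]

\begin{problem}[Sparse singular value certification]
Given any $M$, output an upper bound on $\SSV_\eta(M)^2/n$. An algorithm \emph{certifies the bound $\alpha$} if its output is at most $\alpha$ with high probability when $M\sim\cN(0,1)^{d\times n}$.
\end{problem}

The operator norm certifies the bound $O(1)$, so a bound is called \emph{nontrivial} if it is $o(1)$. Such certificates underlie algorithms for robust estimation, subspace distortion and sparse PCA \cite{DHPT}. We ask how small a bound can be certified for given $n,d,\eta$ and a given running time.

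Throughout, $d\le n\le e^d$, and ``with high probability'' refers to $d\to\infty$.

\subsection{Main Algorithmic Result: Sparse Singular Value Certificates}

\paragraph{Summary of prior work.}
The fourth-moment certificate of Barak et al.\ \cite{BBH} is nontrivial for $\eta=o(1)$ and $n=\omega(\eta d^2)$. The low-degree lower bound of Mao and Wein \cite{MW} points to a threshold at $n\approx\eta^2d^2$. Diakonikolas, Hopkins, Pensia and Tiegel came within a small polynomial factor of that threshold.

\begin{fact}[{\cite[Theorems 1.5 and 4.4]{DHPT}}]\label{fact:old}
For every $p\ge2$, an $n^{O(p)}$-time algorithm certifies the bound
\[
O(\sqrt\eta)+(p\log n)^{O(1)}\,d^{5/(2p)}\Big((\eta^2d^2/n)^{1/4}+\sqrt{d/n}\Big).
\]
\end{fact}

In time $n^{O(1/\epsilon)}$ this is nontrivial for $\eta=o(1)$ and $n\ge d^{\epsilon}(\eta^2d^2+d)$. Replacing $d^\epsilon$ by a polylogarithm takes quasi-polynomial time, and the bound never drops below $\sqrt\eta$. We know of no later improvement; see \cite{ABCS} for a recent discussion.

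\paragraph{Main algorithmic contribution.}
Our first result reaches the threshold with an SoS proof of fixed degree.

\begin{theorem}[Main result; see Theorem~\ref{thm:full} for the SoS version]\label{thm:main}
A polynomial-time algorithm certifies the bound
\[
O\Big(\sqrt\eta+(\eta^2d^2/n)^{1/4}+d/n\Big).
\]
In particular, it is nontrivial whenever $\eta=o(1)$ and $n=\omega(\eta^2d^2+d)$.
\end{theorem}

This is the case $k=2$, $\ell=1$ of a two-parameter family, in which $k$ governs the accuracy and $\ell$ the running time. Put
\begin{equation}\label{eq:R}
R_{k,\ell}=\eta^{1-1/k}\Big(1+\frac{d^k}{n\,\ell^{k-1}}\Big)^{1/(2k)},
\qquad
L=\begin{cases}1&\text{if $\ell=1$ or $n\ge\ell(d/\ell)^{k-1}\log n$,}\\ \log^{1/4}n&\text{otherwise.}\end{cases}
\end{equation}

\begin{theorem}[General tradeoff]\label{thm:tradeoff}
For all integers $k\ge2$ and $1\le\ell\le d/\log n$, an $n^{O(k\ell)}$-time algorithm certifies the bound $O_k\big(L\,(R_{k,\ell}+\sqrt{d/n})\big)$. For $k=2$ it certifies $O(L\,R_{2,\ell}+d/n)$.
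\end{theorem}

For example, if $\eta=o(1)$ and $n\ge d\log n$, then time $n^{O(\ell)}$ gives a nontrivial bound once $n=\omega(\eta^2d^2/\ell)$. As another example, \cite[Section 7.4]{DHPT} gives evidence that certifying $o(\sqrt\eta)$ requires roughly $\eta d^3$ columns when $d^{-1/2}\ll\eta\ll1$. Taking $k=3$ and $\ell=1$ shows that $\omega(\eta d^3)$ columns suffice. Both theorems extend to jointly subgaussian matrices (Section~\ref{sec:transfer}).

\paragraph{Matching lower bounds.}
The lower bounds of \cite{MW,DHPT} lose a polynomial factor in the degree. A more careful version of their calculation shows that the dependence on every parameter in \eqref{eq:R} is right. The degree-$\ell$ advantage is defined in Section~\ref{sec:lower}.

\begin{theorem}\label{thm:lower}
Fix $k\ge2$. Suppose that $1\le\ell\le d$, that $\ell(d/\ell)^{k-1}\le n\le\ell(d/\ell)^k$, and that $\eta\ge\sqrt{\ell/n}$. There is a distribution on $d\times n$ matrices whose degree-$\ell$ advantage against $\cN(0,1)^{d\times n}$ is at most $2$, and under which, with high probability,
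\[
\SSV_\eta(M)^2/n=\Omega_k\big(\min\{R_{k-1,\ell},R_{k,\ell}\}\big).
\]
\end{theorem}

In this range the minimum is $\Omega(\sqrt{d/n})$, and $R_{1,\ell}=\Theta(1)$ is certified by the operator norm. So Theorems~\ref{thm:tradeoff} and~\ref{thm:lower} agree up to a factor $O_k(L)$ in the value and a factor $O(k)$ in the degree. Here $L\ne1$ only if $\ell\ge2$ and $n$ is within a factor $\log n$ of the left end of its range. We do not know how to remove $L$ there.

Theorem~\ref{thm:lower} concerns low-degree polynomials, and is only evidence of hardness for general algorithms. We make no optimality claim for $\eta<\sqrt{\ell/n}$, where certificates that inspect small sets of columns \cite{DKWB} can do better.

\subsection{Algorithmic Applications of Main Result}

\paragraph{Robust covariance estimation.}
A sample of size $n$ is \emph{$\eta$-corrupted} if an adversary has inspected it and replaced at most $\eta n$ of its points.

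\begin{corollary}\label{cor:cov}
Fix $k\ge2$. Let $x$ have mean zero and covariance $\Sigma\succ0$, and suppose $\Sigma^{-1/2}x$ is $O(1)$-subgaussian. For a sufficiently large constant $C$, let
\[
C\eta^{1-1/k}\le\alpha\le\frac1{10},\qquad n\ge C\Big(\frac d{\alpha^2}+\frac{\eta^{2k-2}d^k}{\alpha^{2k}}\Big).
\]
Given $\eta$, $\alpha$ and an $\eta$-corrupted sample of size $n$, a polynomial-time algorithm outputs $\widehat\Sigma$ such that $(1-4\alpha)\Sigma\preceq\widehat\Sigma\preceq(1+4\alpha)\Sigma$ with high probability.
\end{corollary}

The estimator of \cite{DHPT} covers $k=2$, with an extra factor $d^\epsilon$ in the sample size. For every $k$, the term $\eta^{2k-2}d^k/\alpha^{2k}$ is the one in their low-degree lower bound \cite[Section 7.4]{DHPT}. For constant error, we need $O(\eta^2d^2+d)$ samples.

\paragraph{Subspace distortion.}
The \emph{distortion} of a subspace of $\R^n$ is the maximum of $\sqrt n\|y\|_2/\|y\|_1$ over its nonzero vectors. For a random $d$-dimensional subspace, \cite{DHPT} certify distortion $\widetilde O(d^{1/2+\epsilon}/n^{1/4})$ in polynomial time. Guruswami, Hsieh and Raghavendra \cite{GHR} trade dimension against subexponential time when the distortion is small. A tradeoff involving all three quantities was left open in \cite[Section 1.2.2]{DHPT}.

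\begin{corollary}\label{cor:dist}
Let $d\le cn$ for a small constant $c>0$, and let $1\le\ell\le d/\log n$. In time $n^{O(\ell)}$ one can certify, with high probability, that the row span of $M\sim\cN(0,1)^{d\times n}$ has distortion
\[
O\Big(L\big(1+d^{1/2}/(n\ell)^{1/4}\big)\Big).
\]
Here $L=1$ if $\ell=1$ or $n\ge d\log n$, and $L=\log^{1/4}n$ otherwise.
\end{corollary}

\paragraph{Organization.}
Section~\ref{sec:tech} is an overview and Section~\ref{sec:prelim} collects tools. Section~\ref{sec:cert} constructs the certificates for Gaussian matrices, and Section~\ref{sec:transfer} transfers them to subgaussian ones. The applications are proved in Section~\ref{sec:apps} and the lower bound in Section~\ref{sec:lower}.

\section{Techniques}\label{sec:tech}

The proof of Fact~\ref{fact:old} bounds a Schatten-$p$ norm of $\sum_{i\in S}x_ix_i^\top$, at a cost of $d^{O(1/p)}$. We instead keep the direction $v$ as a variable.

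\paragraph{One Cauchy--Schwarz step and a partial transpose.}
Let $T_i=x_ix_i^\top-I$ and $Z=\sum_{i\in S}\ip{x_i,v}^2$. Then
\[
(Z-|S|)^2\le\Big\|\sum_{i\in S}T_iv\Big\|^2=\sum_{i\in S}\|T_iv\|^2+\sum_{i\ne j\in S}v^\top T_iT_jv .
\]
The first sum is $O(dZ+|S|)$. The second is a quadratic form in $\mathbf 1_S\otimes v$, and its $(i,j)$ block can be taken to be either $T_iT_j$ or $T_jT_i$. The first choice gives a matrix of norm about $nd$, but the second gives norm about $n+d\sqrt n$. This leads to $Z\lesssim d+\sqrt{|S|(n+d\sqrt n)}$, which is Theorem~\ref{thm:main}. Regrouping indices after Cauchy--Schwarz is familiar for random $3$-tensors \cite{HSS}; the argument of Ge and Ma \cite{GM} is the closest to ours.

\paragraph{Higher accuracy and higher degree.}
For smaller bounds we replace $y^2-1$ by the $k$th Hermite polynomial. To use more time we replace $v$ by $v^{\otimes\ell}$, as in the Kikuchi and bosonic methods for tensor PCA \cite{WEM,Has}; see \cite{KX,SH} for sharp analyses in models with independent entries. In our setting the lifted operators are too large on the vectors $x_i^{\otimes\ell}$. We normalize each operator to be a contraction. The normalization costs no more than the diagonal terms, which we were paying for already.

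\paragraph{Removing logarithms.}
After decoupling, our matrices have blocks $G_{ij}B_{ij}$, where $G$ is a matrix of Gaussian inner products independent of $B$. We compare their trace moments with those of a smaller scalar matrix. This adapts the compression method of Bandeira and van Handel \cite{BvH} to noncommuting blocks. The scalar case is the masked covariance problem, for which the bounds in \cite{LV,CGT} carry logarithmic factors.

When $n$ is very close to a power of $d$, the largest block still contributes a logarithm. For $\ell=1$ we avoid it by using a product of two or four inner products in place of one.

\section{Preliminaries}\label{sec:prelim}

We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $k$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Unmarked matrix norms are operator norms. For a random matrix $W$, $\|W\|_{L^p}$ means $(\E\|W\|^p)^{1/p}$.

We use two standard estimates. A standard Gaussian $a\times b$ matrix satisfies $\|W\|_{L^p}=O(\sqrt a+\sqrt b+\sqrt p)$ \cite{Ver}. Independent $a\times a$ matrices $0\preceq E_i\preceq I$ satisfy the matrix Chernoff bound $\E\|\sum E_i\|\le2\|\sum\E E_i\|+\log a$ \cite[Theorem 5.1.1]{Tro}.

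\subsection{Sum-of-Squares Proofs and Pseudo-Expectations}

A \emph{pseudo-expectation} of degree $D$ is a linear functional $\pE$ on polynomials of degree at most $D$, with $\pE1=1$ and $\pE P^2\ge0$. It satisfies a constraint $Q=0$ if $\pE PQ=0$, and a constraint $Q\ge0$ if $\pE P^2Q\ge0$, for all $P$ of admissible degree. Pseudo-expectations obey the Cauchy--Schwarz inequality.

For real $0<s\le n$, let $\cB_s=\{w_i^2=w_i\ \forall i\in[n],\ \sum_iw_i\le s\}$. Write $y_i=\ip{x_i,v}$ and define
\[
\val_D(M,s)=\max\Big\{\pE\sum_iw_iy_i^2\ :\ \pE\text{ has degree $D$ and satisfies }\cB_s\cup\{\|v\|^2=1\}\Big\}.
\]
This is nondecreasing in $s$ and nonincreasing in $D$, and $\SSV_\eta(M)^2\le\val_D(M,\eta n)\le\|M\|^2$. Our algorithm solves this semidefinite program, in time $n^{O(D)}$. As in \cite[Section 3.1]{DHPT}, we ignore exponentially small numerical errors. By duality \cite{JH}, for every $\beta>\val_D(M,s)$ there is a degree-$D$ SoS proof of $\sum_iw_iy_i^2\le\beta$ from the constraints. Polynomial identities below are understood modulo $w_i^2=w_i$ and $\|v\|^2=1$.

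\begin{lemma}\label{lem:measure}
Suppose $\max_i\|x_i\|\le5\sqrt d$. Let $\pE$ be as above, and let $D_0\le D-4$ be even.
\begin{enumerate}
\item[(a)] Let $P(v)$ have degree at most $D_0$, be nonnegative on the unit sphere, and be invariant under the orthogonal maps fixing $x_i$. Then $\pE w_iP\ge0$.
\item[(b)] There is a positive measure $\nu$ on $[-5\sqrt d,5\sqrt d]$, of mass at most $s$, such that $\int f\dd\nu=\pE\sum_iw_if(y_i)$ for all polynomials $f$ of degree at most $D_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By invariance, $P$ is a polynomial in $y_i$ and $\|v\|^2$. It therefore reduces to a polynomial in $y_i$ that is nonnegative on $[-\|x_i\|,\|x_i\|]$. By the Markov--Luk\'acs theorem, this polynomial equals $S_0+(\|x_i\|^2-y_i^2)S_1$ for sums of squares $S_0,S_1$, with both terms of degree at most $D_0$. Since $w_i=w_i^2$ and $\|x_i\|^2\|v\|^2-y_i^2$ is a sum of squares, (a) follows.

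By (a), the functional in (b) is nonnegative on polynomials that are nonnegative on the interval. The Hahn--Banach and Riesz theorems give $\nu$.
\end{proof}

For Gaussian $M$ the hypothesis on the columns fails with probability at most $ne^{-8d}<0.01$.

\subsection{Moments and Polynomials}

Let $\He_k$ be the monic Hermite polynomials, defined by $e^{\theta y-\theta^2/2}=\sum_k\He_k(y)\theta^k/k!$. Let $z^1,\dots,z^k\sim\cN(0,I_d)$ be independent and let $x=k^{-1/2}\sum_bz^b$. For unit $v$ we have the standard decoupling identity
\begin{equation}\label{eq:hermite}
\E\Big[\prod_{b=1}^k\ip{z^b,v}\ \Big|\ x\Big]=k^{-k/2}\,\He_k(\ip{x,v}).
\end{equation}
Indeed, the conditional expectation of $\exp\sum_b(\theta_b\ip{z^b,v}-\theta_b^2/2)$ is $e^{\theta\ip{x,v}-\theta^2/2}$ with $\theta=k^{-1/2}\sum_b\theta_b$. Now compare the coefficients of $\theta_1\cdots\theta_k$.

\section{Certificates for Sparse Singular Values}\label{sec:cert}

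In this section $M\sim\cN(0,1)^{d\times n}$, $k\ge2$ and $1\le\ell\le d/\log n$. We set
\[
s=\eta n,\qquad t=d/\ell\ge\log n,\qquad n_j=\ell t^j,\qquad D=10k\ell .
\]
Thus $n_1=d$ and $n_k=dt^{k-1}$.

\begin{theorem}[SoS version of Theorems~\ref{thm:main} and~\ref{thm:tradeoff}]\label{thm:full}
With probability at least $0.8$,
\[
\frac{\val_D(M,s)}n\lesssim\begin{cases}L\,R_{2,\ell}+d/n&\text{if }k=2,\\ L\,(R_{k,\ell}+\sqrt{d/n})&\text{if }k\ge3.\end{cases}
\]
\end{theorem}

Section~\ref{sec:transfer} raises the probability to $1-2e^{-d}$. We assume that $d$ is large in terms of $k$; otherwise $n$ is bounded and the theorem is trivial.

We derive the theorem from two lemmas, proved in the following subsections. Their events include $\max_i\|x_i\|\le5\sqrt d$. Their inequalities hold simultaneously for all feasible $\pE$ of degree $D$ and all polynomials $f$ of degree at most $2k\ell$. The measure $\nu$ is the one given by Lemma~\ref{lem:measure} with $D_0=6k\ell$.

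\begin{lemma}[Hermite inequality]\label{lem:key}
Suppose $\ell=1$ or $n\le2^kn_k$. Let $\Lambda=n+\sqrt{n_k(n+n_{k-1}\log n)}$. With probability at least $0.9$,
\[
\Big(\int f\,\He_k\dd\nu\Big)^2\lesssim\int f^2\,(\Lambda+d\,y^{2k-2})\dd\nu .
\]
\end{lemma}

\begin{lemma}[$n$ close to a power of $d$]\label{lem:corner}
Suppose $\ell=1$ and $d^{k-1}\le n\le d^{k-1}\log n$. With probability at least $0.9$, the following holds.
\begin{enumerate}
\item[(a)] If $k\ge3$, then $\big(\int f\,\He_k\dd\nu\big)^2\lesssim\int f^2\,(\sqrt{nd^k}+d^2y^{2k-4})\dd\nu$.
\item[(b)] If $k=2$, then $\val_D(M,s)\lesssim d+(s^2nd^2)^{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
We must bound $Z=\int y^2\dd\nu$. Let $\nu'$ be the restriction of $\nu$ to $\{y^2\le25t\}$, and let $\nu''=\nu-\nu'$.

\emph{Step 1: a truncated moment.} Assume the hypothesis and the event of Lemma~\ref{lem:key}. Define
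\[
q(y)=\frac1\ell\sum_{j=0}^{\ell-1}\Big(1-\frac{y^2}{25d}\Big)^j .
\]
Summing the geometric series shows that $\frac12\min\{1,25t/y^2\}\le q\le\min\{1,25t/y^2\}$ on the support of $\nu$. Put $J=\int y^{2k}q^{k-1}\dd\nu$ and take $f=y^kq^{k-1}$. Since $n_{k-1}\log n\le n_k$, we have $\Lambda\lesssim n+n_k$. Pointwise,
\[
f\,\He_k\ge\tfrac12y^{2k}q^{k-1}-C,\qquad f^2(\Lambda+dy^{2k-2})\lesssim(n+n_k)\,y^{2k}q^{k-1}.
\]
Lemma~\ref{lem:key} gives $J\lesssim s+\sqrt{(n+n_k)J}$. Hence
\begin{equation}\label{eq:J}
\int y^{2k}\dd\nu'\lesssim J\lesssim n+n_k,\qquad\int y^2\dd\nu''\lesssim d .
\end{equation}
For the last bound, note that $\nu''=0$ if $\ell=1$. Otherwise $n\lesssim n_k$, and the integral is $\lesssim J/t^{k-1}\lesssim d$.

\emph{Step 2: $n\ge n_k$.} Decrease $\ell$ to the least positive integer with $n\ge d^k/\ell^{k-1}$. Then $\ell=1$ or $n\le2^kn_k$, so Step 1 applies. By H\"older's inequality, $Z\lesssim s^{1-1/k}n^{1/k}+d$, which suffices. From now on $n<n_k$, and so
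\begin{equation}\label{eq:target}
nR_{k,\ell}\asymp s^{1-1/k}(nn_k)^{1/(2k)}=s\sqrt t\,\big(n\ell/s^2\big)^{1/(2k)}.
\end{equation}

\emph{Step 3: $k=2$.} If $\ell=1$ and $n\le d\log n$, use Lemma~\ref{lem:corner}(b). Otherwise $\Lambda\lesssim L^2\sqrt{nn_2}$. Lemma~\ref{lem:key} with $f=1$ gives $Z\lesssim s+\sqrt{s\Lambda+dZ}$. Thus $Z\lesssim\sqrt{s\Lambda}+d$, as required.

\emph{Step 4: $k\ge3$.} At $s=\sqrt{n\ell}$ the right side of \eqref{eq:target} equals $\sqrt{nd}$. By monotonicity we may therefore assume $s\ge\sqrt{n\ell}$. The right side is then at least $\sqrt{nd}$ and is nondecreasing in $k$. If $n<n_{k-1}$, the claim follows by induction from the case $k-1$, whose value of $L$ is no larger. So assume $n_{k-1}\le n<n_k$.

Put $\Lambda_0=L^2\sqrt{nn_k}$ and $\lambda=(\Lambda_0/s)^{1/(2k)}\ge1$, and write $Z=\theta s\lambda^2$. It suffices to show $\theta\lesssim1$. Choose $\delta\in\{0,1\}$ with $k+\delta$ even, and take $f=y^\delta q^{k-1}$. We claim that
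\begin{equation}\label{eq:second}
\Big(\int f\,\He_k\dd\nu\Big)^2\lesssim\Lambda_0\int y^{2\delta}\dd\nu+n\ell t^2 .
\end{equation}
If $\ell=1$ and $n\le d^{k-1}\log n$, this follows from Lemma~\ref{lem:corner}(a). Indeed, \eqref{eq:J} with $k-1$ in place of $k$ gives $\int y^{2k-4+2\delta}\dd\nu\le s+\int y^{2k-2}\dd\nu\lesssim n$. In all other cases $\Lambda\lesssim\Lambda_0$, and \eqref{eq:second} follows from Lemma~\ref{lem:key}, because
\[
d\int f^2y^{2k-2}\dd\nu\le d(s+J)\lesssim dn_k=n_{k-1}\ell t^2\le n\ell t^2 .
\]

Since $s\ge\sqrt{n\ell}$, $\Lambda_0\ge\sqrt{n\ell}\,t^{k/2}$ and $k+\delta\ge4$, we have
\[
s^2\lambda^{2(k+\delta)}=s^{1-\delta/k}\Lambda_0^{1+\delta/k}\ge n\ell\,t^{(k+\delta)/2}\ge n\ell t^2 .
\]
So the right side of \eqref{eq:second} is $\lesssim(1+\theta)s^2\lambda^{2(k+\delta)}$. Using $f\,\He_k\ge\frac12y^{k+\delta}q^{k-1}-C$, we get
\[
\int y^{k+\delta}\dd\nu'\lesssim\sqrt{1+\theta}\;s\lambda^{k+\delta}.
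\]
H\"older's inequality and \eqref{eq:J} now give $Z\lesssim(1+\theta)^{1/4}s\lambda^2+d$. Finally $d\le\sqrt{nd}\le s\lambda^2$, so $\theta\lesssim(1+\theta)^{1/4}$ and $\theta\lesssim1$.

Each case used at most two events of probability at least $0.9$.
\end{proof}

\subsection{Proof of the Hermite Inequality}\label{sec:hermite}

Let $G=YY'^\top$, where $Y$ and $Y'$ are independent standard Gaussian $n\times d$ matrices. For a matrix $B=(B_{ij})_{i,j\in[n]}$ with blocks of equal size, let $G\odot B$ have blocks $G_{ij}B_{ij}$. Put $\sigma_*(B)=\max_{i,j}\|B_{ij}\|$, and let $\sigma(B)$ be the largest operator norm of a block row or block column of $B$. We prove the next lemma in Section~\ref{sec:norm}.

\begin{lemma}[Block norm bound]\label{lem:norm}
Let $B$ be deterministic, with $P$ rows in total. For every positive integer $N\ge\log P$,
\[
\|G\odot B\|_{L^{2N}}\le C\sqrt{N+d}\,\max\Big\{\sqrt N\,\sigma_*(B),\ \sigma(B),\ \|B\|/\sqrt N\Big\},
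\]
where $C$ is an absolute constant.
\end{lemma}

The construction has a parameter $m\in\{1,2\}$, with $r=k-m\ge1$. Lemma~\ref{lem:key} uses $m=1$ and Lemma~\ref{lem:corner}(a) uses $m=2$. For the analysis only, write $x_i=k^{-1/2}\sum_{b\le k}z_i^b$ with independent standard Gaussian vectors $z_i^b$.

\paragraph{The operators.}
For $z\in\R^d$, define $a(z):(\R^d)^{\otimes\ell}\to(\R^d)^{\otimes(\ell-1)}$ by
\[
a(z)=\frac1{\sqrt{\ell d}}\sum_{j=1}^\ell I^{\otimes(j-1)}\otimes z^\top\otimes I^{\otimes(\ell-j)} .
\]
For unit $v$, direct computation gives
\begin{equation}\label{eq:a}
a(z)v^{\otimes\ell}=t^{-1/2}\ip{z,v}\,v^{\otimes(\ell-1)},\qquad
\|a(z)^\top v^{\otimes(\ell-1)}\|^2=\frac{\|z\|^2+(\ell-1)\ip{z,v}^2}d .
\end{equation}
For standard Gaussian $z$, Cauchy--Schwarz over $j$ gives $\E a(z)^\top a(z)\preceq I/t$. Set
\[
A_i=a(z_i^1)\otimes\dots\otimes a(z_i^r),\qquad C_i=(I+A_iA_i^\top)^{-1/2}A_i,\qquad g_i=z_i^{r+1}\otimes\dots\otimes z_i^k .
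\]
Then $\|C_i\|\le1$ and $\E C_i^\top C_i\preceq\E A_i^\top A_i\preceq t^{-r}I$. By the matrix Chernoff bound,
\begin{equation}\label{eq:kappa}
\kappa:=\Big\|\sum_iC_i^\top C_i\Big\|\qquad\text{satisfies}\qquad\E\kappa\lesssim N_0:=nt^{-r}+\ell\log n .
\end{equation}
Let $B_{ij}=C_i\otimes C_j^\top$. Up to the order of its coordinates, $B$ equals $\mathbf C\otimes\mathbf C^\top$, where $\mathbf C$ is the vertical stack of the $C_i$ and $\|\mathbf C\|=\sqrt\kappa$. Its block rows are $C_i\otimes\mathbf C^\top$ and its block columns are $\mathbf C\otimes C_j^\top$. Hence
\begin{equation}\label{eq:B}
\sigma_*(B)\le1,\qquad\sigma(B)\le\sqrt\kappa,\qquad\|B\|=\kappa .
\end{equation}
Finally, let $K$ have blocks $\ip{g_i,g_j}B_{ij}$ for $i\ne j$, and zero diagonal blocks.

\paragraph{The SoS inequality.}
Define the vectors of polynomials
\[
\psi=v^{\otimes r\ell},\qquad\phi_i=w_if(y_i)\,(I+A_iA_i^\top)^{1/2}\,v^{\otimes r(\ell-1)} .
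\]
By \eqref{eq:a},
\begin{align*}
u_i:=\ip{\phi_i,C_i\psi}&=t^{-r/2}\,w_if(y_i)\prod_{b\le r}\ip{z_i^b,v},\\
\|\phi_i\|^2&=w_if(y_i)^2\Big(1+\prod_{b\le r}\frac{\|z_i^b\|^2+(\ell-1)\ip{z_i^b,v}^2}d\Big).
\end{align*}
Moreover, $u_iu_j=\ip{\phi_i\otimes\psi,\,B_{ij}(\psi\otimes\phi_j)}$. The off-diagonal part of $\|\sum_iu_ig_i\|^2$ is therefore the bilinear form of $K$ at two vectors, each of squared norm $\sum_i\|\phi_i\|^2$. It follows that
\begin{equation}\label{eq:cs}
\Big(\pE\sum_iu_i\ip{g_i,v^{\otimes m}}\Big)^2\le\pE\Big\|\sum_iu_ig_i\Big\|^2\le\pE\sum_i\|g_i\|^2u_i^2+\|K\|\,\pE\sum_i\|\phi_i\|^2 .
\end{equation}
All polynomials here have degree at most $8k\ell$.

Now fix $M$ with $\max_i\|x_i\|\le5\sqrt d$, fix $\pE$ and $f$, and average over the $z_i^b$ given $M$. Conditionally, $z_i^b\sim\cN(x_i/\sqrt k,(1-1/k)I)$. For unit $v$, H\"older's inequality gives
\begin{align*}
\E\Big[\|g_i\|^2\prod_{b\le r}\ip{z_i^b,v}^2\,\Big|\,M\Big]&\lesssim d^m(1+y_i^{2r}),\\
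\E\Big[\prod_{b\le r}\frac{\|z_i^b\|^2+(\ell-1)\ip{z_i^b,v}^2}d\,\Big|\,M\Big]&\lesssim1+t^{-r}y_i^{2r}.
\end{align*}
Both sides are polynomials in $v$ that are invariant under the orthogonal maps fixing $x_i$. By Lemma~\ref{lem:measure}(a), we may multiply these inequalities by $w_if(y_i)^2$ and apply $\pE$.

By \eqref{eq:hermite}, the quantity squared on the left of \eqref{eq:cs} has conditional mean $t^{-r/2}k^{-k/2}\int f\,\He_k\dd\nu$. Take square roots in \eqref{eq:cs}, then conditional expectations, and use Cauchy--Schwarz. With $\Gamma=\E[\|K\|\mid M]$, we obtain
\begin{equation}\label{eq:general}
\Big(\int f\,\He_k\dd\nu\Big)^2\lesssim\int f^2\Big(d^m(1+y^{2r})+\Gamma\,(t^r+y^{2r})\Big)\dd\nu .
\end{equation}
The number $\Gamma$ depends only on $M$, and $\Gamma\le20\E\|K\|$ with probability at least $0.95$.

\paragraph{Decoupling.}
Let $U$ be a uniformly random subset of $[n]$. Then $K$ is four times the average over $U$ of its restriction to the blocks in $U\times U^c$. The $g_i$ are independent of $B$. So each restriction is distributed as a submatrix of $G\odot B$ if $m=1$. If $m=2$, it is distributed as a submatrix of $G\odot(G'\odot B)$. Here $G'$ is a copy of $G$, and $G,G',B$ are independent. Thus
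\begin{equation}\label{eq:decouple}
\E\|K\|\le4\E\|G\odot B\|\quad(m=1),\qquad\E\|K\|\le4\E\|G\odot(G'\odot B)\|\quad(m=2).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Take $m=1$. Given $B$, apply Lemma~\ref{lem:norm} with $N=\lceil\kappa+2k\ell\log n\rceil$. By \eqref{eq:B}, it gives the bound $O(N+\sqrt{dN})$. Then \eqref{eq:kappa}, \eqref{eq:decouple} and Jensen's inequality give $\E\|K\|\lesssim N_0+\sqrt{dN_0}$. The same bound holds for $\Gamma$ with probability at least $0.95$.

We have $t^rN_0=n+n_{k-1}\log n$ and $t^rd=n_k\ge n_{k-1}\log n$. Hence $t^r\Gamma\lesssim\Lambda$. Also $d\le\Lambda$. The only remaining term of \eqref{eq:general} to control is $\Gamma y^{2r}$. If $\ell=1$, then $y^{2r}\lesssim t^r$ on the support of $\nu$. If $n\le2^kn_k$, then $N_0\lesssim d$, and so $\Gamma\lesssim d$. In both cases the lemma follows.
\end{proof}

\subsection{Proof of the Block Norm Bound}\label{sec:norm}

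\begin{proof}[Proof of Lemma~\ref{lem:norm}]
By scaling, assume $\sigma_*(B)\le1$, $\sigma(B)\le\sqrt N$ and $\|B\|\le N$. We must show that $X=G\odot B$ satisfies $\|X\|_{L^{2N}}=O(\sqrt{N(N+d)})$. Expand
\[
\E\tr(XX^\top)^N=\sum_{i_1,j_1,\dots,i_N,j_N}\E\big[G_{i_1j_1}G_{i_2j_1}\cdots G_{i_Nj_N}G_{i_1j_N}\big]\,\tr\big(B_{i_1j_1}B_{i_2j_1}^\top\cdots B_{i_Nj_N}B_{i_1j_N}^\top\big).
\]
The \emph{shape} $\pi$ of a term records the equalities among the $i$'s and among the $j$'s. Say it has $a$ row classes and $b$ column classes, so $a,b\le N$. The expectation depends only on $\pi$. We call it $\mu(\pi)$; it is nonnegative because every monomial in independent standard Gaussians has nonnegative mean.

Let $T(\pi)$ be the sum of the traces over all labelings of the classes by $[n]$ that are injective on row classes and on column classes. We claim that
\begin{equation}\label{eq:shape}
|T(\pi)|\le P\,(2e)^{a+b}N^{a+b-1}.
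\end{equation}

\emph{Step 1: dropping injectivity.} We use color coding \cite{AYZ}. Let $\chi:[n]\to[a]$ be uniformly random. For a labeling $\iota$ of the row classes, $\chi\circ\iota$ is onto with probability $a!/a^a$ if $\iota$ is injective, and never otherwise. By inclusion--exclusion,
\[
\mathbf 1[\iota\text{ is injective}]=\frac{a^a}{a!}\,\E_\chi\sum_{F\subseteq[a]}(-1)^{a-|F|}\,\mathbf 1\big[\iota\text{ takes values in }\chi^{-1}(F)\big].
\]
Do the same for the column classes. The coefficients have total absolute value at most $(2e)^{a+b}$. So it suffices to bound by $PN^{a+b-1}$ the absolute value of the sum over \emph{all} labelings with row labels in a given set $U$ and column labels in a given set $U'$. Restricting $B$ to $U\times U'$ preserves our three norm assumptions.

\emph{Step 2: a product of operators.} As in \cite{MS}, we write this sum as a matrix product. Let $c_0,c_1,\dots,c_{2N}=c_0$ be the classes in the order visited, and fix the label of $c_0$. Let $V_h$ be the set of classes other than $c_0$ that are visited both at some time $\le h$ and at some time $\ge h$. Then $V_0=V_{2N}=\emptyset$ and
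\[
c_h\in V_h\cup\{c_0\},\qquad V_{h-1}\setminus V_h\subseteq\{c_{h-1}\},\qquad V_h\setminus V_{h-1}\subseteq\{c_h\}.
\]

Define a block matrix $W_h$ with rows indexed by labelings of $V_{h-1}$ and columns by labelings of $V_h$. If the two labelings disagree on $V_{h-1}\cap V_h$, the block is zero. Otherwise it is the factor $B_{ij}$ or $B_{ij}^\top$ that they assign to step $h$. Each class lies in $V_h$ for an interval of times $h$. Hence $W_1\cdots W_{2N}$ is exactly the sum, over labelings, of the products $B_{i_1j_1}B_{i_2j_1}^\top\cdots B_{i_1j_N}^\top$.

The matrix $W_h$ is a direct sum over the labelings of $V_{h-1}\cap V_h$. Each summand is a submatrix of $B$ or $B^\top$. It is a single block if $|V_{h-1}\triangle V_h|=0$, and it lies in one block row or block column if $|V_{h-1}\triangle V_h|=1$. The only other case is $|V_{h-1}\triangle V_h|=2$. In every case,
\[
\|W_h\|\le N^{|V_{h-1}\triangle V_h|/2}.
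\]
Each of the $a+b-1$ classes other than $c_0$ enters once and leaves once, so $\|W_1\cdots W_{2N}\|\le N^{a+b-1}$. Taking the trace and summing over the label of $c_0$ costs a factor of at most $P$. This proves \eqref{eq:shape}.

\emph{Step 3: comparison.} Let $G_0=Y_0Y_0'^\top$, where $Y_0,Y_0'$ are independent standard Gaussian $2N\times d$ matrices. Each shape has at least $N^{a+b}$ injective labelings by $[2N]$. Since $\mu(\pi)\ge0$,
\[
\E\|X\|^{2N}\le\frac{P(2e)^{2N}}N\sum_\pi\mu(\pi)N^{a+b}\le\frac{P(2e)^{2N}}N\E\tr(G_0G_0^\top)^N\le2P(2e)^{2N}\E\|G_0\|^{2N}.
\]
Given $Y_0'$, the matrix $G_0$ is distributed as $W(Y_0'Y_0'^\top)^{1/2}$ for a standard Gaussian $2N\times2N$ matrix $W$. Therefore $\|G_0\|_{L^{2N}}=O(\sqrt N(\sqrt N+\sqrt d))$. As $P\le e^N$, taking $2N$th roots finishes the proof.
\end{proof}

\subsection{Removing the Last Logarithm in Polynomial Time}

We now prove Lemma~\ref{lem:corner}. Here $\ell=1$ and $\log n\lesssim\log d$. For a nonnegative random variable $\xi$, write $\xi\prec\beta$ if $\|\xi\|_{L^p}=O(\beta)$ whenever $p=O(\log n)$. This relation is preserved by products of boundedly many variables and by maxima of $n^{O(1)}$ variables. With $\gamma=\sqrt{d\log n}$, we have $|G_{ij}|\prec\gamma$ and $\|G\|\prec n$.

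Lemma~\ref{lem:norm} with $N=\lceil d^{2/3}\rceil$ shows that every deterministic $B$ with $n^{O(1)}$ rows satisfies
\begin{equation}\label{eq:star}
\|G\odot B\|\prec d^{5/6}\sigma_*(B)+d^{1/2}\sigma(B)+d^{1/6}\|B\| .
\end{equation}
When $B$ is random and independent of $G$, we apply this conditionally on $B$.

\begin{proof}[Proof of Lemma~\ref{lem:corner}(a)]
Use the construction of Section~\ref{sec:hermite} with $m=2$. Then $\E\kappa\lesssim\kappa_0:=n/d^{k-2}$, and $d\le\kappa_0\le d\log n$. Condition on $B$ and put $B'=G'\odot B$. Apply \eqref{eq:star} to $B$ and to each of its block rows and block columns, padded with zeros. By \eqref{eq:B},
\[
\sigma_*(B')\prec\gamma,\qquad\sigma(B')\prec d^{5/6}+\sqrt{d\kappa},\qquad\|B'\|\prec d^{5/6}+\sqrt{d\kappa}+d^{1/6}\kappa .
\]
A second application gives $\|G\odot B'\|\prec d^{5/6}\gamma+d\sqrt\kappa+d^{1/3}\kappa$. By \eqref{eq:decouple}, $\E\|K\|\lesssim d\sqrt{\kappa_0}$. So with probability at least $0.95$ we have $t^r\Gamma\lesssim d^{k-1}\sqrt{\kappa_0}=\sqrt{nd^k}$. Now use \eqref{eq:general}, together with $y^{2r}\lesssim t^r$ and $d^2\le\sqrt{nd^k}$.
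\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:corner}(b)]
Here $d\le n\le d\log n$. Put $\beta=(s^2nd^2)^{1/4}$. If $s\ge n^{3/2}/d$, then $\beta\ge n$, and $\val_D(M,s)\le\|M\|^2\lesssim n$ suffices. So assume $s\le n^{3/2}/d\le\sqrt n\log n$.

\emph{Reduction to a four-cycle.} Let $u_i=w_iy_i$ and $Q=\|u\|^2=\ip{Mu,v}$. Let $H_{ij}=w_iw_j\ip{x_i,x_j}$ for $i\ne j$, and $H_{ii}=0$. Cauchy--Schwarz and two uses of AM--GM give SoS proofs of
\begin{gather*}
Q^2\le\|Mu\|^2\le25dQ+u^\top Hu,\\
u^\top Hu\le\frac\beta2Q+\frac{\ip{H^2,uu^\top}}{2\beta}\le\frac\beta2Q+\frac{Q^2}2+\frac{\tr H^4}{8\beta^2}.
\end{gather*}
Hence $(\pE Q)^2\le(50d+\beta)\pE Q+\pE\tr H^4/(4\beta^2)$. It suffices to show that $\pE\tr H^4\lesssim\beta^4$.

We center the cycle as in \cite{DHPT}. Let $T_i=x_ix_i^\top-I$. Define the $n^2\times n^2$ matrix $F$ by $F_{(i,i'),(j,j')}=\tr(T_iT_jT_{i'}T_{j'})$ if the four indices are distinct, and by zero otherwise. With probability $0.99$, $|\ip{x_i,x_j}|\lesssim\gamma$ for all $i\ne j$. Expanding the trace then shows that, for distinct indices,
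\[
F_{(i,i'),(j,j')}=\ip{x_i,x_j}\ip{x_j,x_{i'}}\ip{x_{i'},x_{j'}}\ip{x_{j'},x_i}+O(\gamma^3).
\]
Monomials in $w$ of degree at most four have nonnegative pseudo-expectation, and $\pE(\sum_iw_i)^h\le s^h$ for $h\le4$. Therefore
\[
\pE\tr H^4\le s^2\|F\|+O(s^4\gamma^3+s^3\gamma^4),
\]
where the last term covers $i=i'$ and $j=j'$. Both error terms are $O(s^2nd^2)$ in our range. By Markov's inequality, it remains to prove $\E\|F\|\lesssim nd^2$.

\emph{Decoupling.} Color $[n]$ uniformly with four colors. Then $F$ is $4^4$ times the average of its restriction to the entries where $i,j,i',j'$ have colors $1,2,3,4$ respectively. Write $x_i=(z_i^1+z_i^2)/\sqrt2$ as before, so that $T_i=2\E[z_i^1(z_i^2)^\top\mid x_i]$. Replacing each $T_i$ by $z_i^1(z_i^2)^\top$ turns the trace into
\[
\ip{z_i^2,z_j^1}\ip{z_j^2,z_{i'}^1}\ip{z_{i'}^2,z_{j'}^1}\ip{z_{j'}^2,z_i^1}.
\]
On a restriction, the eight families of vectors appearing here are independent. By Jensen's inequality, $\E\|F\|\le2^{12}\E\|G^1\odot B\|$, where now
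\[
B_{ij}(i',j')=G^2_{i'j}\,G^3_{i'j'}\,G^4_{ij'}
\]
and $G^1,\dots,G^4$ are independent copies of $G$.

\emph{The norm.} Each block $B_{ij}$ is $G^3$ multiplied on both sides by diagonal matrices, so $\sigma_*(B)\prec n\gamma^2$. The matrix $B$ acts on an array indexed by $(j,j')$ in three steps: multiplication by $G^2$, entrywise multiplication by $G^3$, and multiplication by $G^4$. So $\|B\|\prec n^2\gamma$.

To bound block row $i$, let $W_{i'j'}=G^3_{i'j'}G^4_{ij'}$. Then $\|W\|\prec n\gamma$. A row of $W$ is distributed as $\|z\|\|z'\|\,(\xi_h\xi'_h)_{h\le n}$, for independent standard Gaussian $z,z'\in\R^d$ and $\xi,\xi'\in\R^n$. Its norm is at most $\|z\|\|z'\|\|\xi\|_4\|\xi'\|_4\prec d\sqrt n$.

Block row $i$ of $B$ equals $G^2\odot B'$, where $B'_{i'j}$ is row $i'$ of $W$ for every $j$. We have
\[
\sigma_*(B')\prec d\sqrt n,\qquad\sigma(B')=\max\{\sqrt n\,\sigma_*(B'),\|W\|\}\prec nd,\qquad\|B'\|=\sqrt n\|W\|\prec n^{3/2}\gamma .
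\]
By \eqref{eq:star}, the block row has norm $\prec nd^{3/2}$. Block columns are symmetric, so $\sigma(B)\prec nd^{3/2}$. A final application of \eqref{eq:star} gives
\[
\|G^1\odot B\|\prec d^{5/6}n\gamma^2+nd^2+d^{1/6}n^2\gamma\lesssim nd^2 .\qedhere
\]
\end{proof}

\section{Transfer Results: Certificates for Subgaussian Data}\label{sec:transfer}

The transfer argument in this section is from \cite{DHPTb}.

\begin{theorem}\label{thm:subg}
Let $M$ be a centered random $d\times n$ matrix with $\|\ip{T,M}\|_{\psi_2}\le\tau\|T\|_F$ for all $T$. With probability at least $1-2e^{-d}$, the bound of Theorem~\ref{thm:full} holds with an additional factor $\tau^2$.
\end{theorem}

\begin{proof}
For each feasible $\pE$, the map $M\mapsto\pE\sum_iw_i\ip{x_i,v}^2$ is a positive semidefinite quadratic form bounded by $\|M\|_F^2$. Hence $\Psi(M)=\val_D(M,s)^{1/2}$ is a seminorm. It equals $\sup_{T\in\mathcal T}\ip{T,M}$ for some subset $\mathcal T$ of the Frobenius unit ball.

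Let $M_0$ be standard Gaussian. Since $\Psi$ is $1$-Lipschitz, $\E\Psi(M_0)$ exceeds the median of $\Psi(M_0)$ by at most $1$, and Theorem~\ref{thm:full} bounds that median. Talagrand's comparison inequality \cite[Section 8.6]{Ver} states that $\Psi(M)\le C\tau(\E\Psi(M_0)+h)$ with probability at least $1-2e^{-h^2}$. Take $h=\sqrt d$.
\end{proof}

Applied to Gaussian $M$, this completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:tradeoff}.

\section{Applications: Robust Statistics and Subspace Distortion}\label{sec:apps}

\subsection{Robust Covariance Estimation}

We adapt the reduction of \cite{KSS} and \cite[Section 6.1]{DHPT} to the form of our certificate.

\begin{proof}[Proof of Corollary~\ref{cor:cov}]
Let $x_i^*$ be the clean points and $x_i$ the observed ones. Since $n\ge Cd/\alpha^2$, with high probability \cite[Section 4.7]{Ver},
\begin{equation}\label{eq:c1}
(1-\alpha)\Sigma\preceq\frac1n\sum_ix_i^*(x_i^*)^\top\preceq(1+\alpha)\Sigma .
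\end{equation}
Theorem~\ref{thm:subg} with $\ell=1$ gives, with high probability, a degree-$O(k)$ SoS proof of $\frac1n\sum_iw_i\ip{\Sigma^{-1/2}x_i^*,v}^2\le\alpha$ from $\cB_{2\eta n}$ and $\|v\|^2=1$.

Average this proof over $v\mapsto-v$, so that each squared polynomial can be taken even or odd in $v$. Substitute $v/\|v\|$, clear denominators by an even power of $\|v\|$, and then substitute $\Sigma^{1/2}v$. For some $h=O(k)$, this gives a degree-$O(k)$ SoS proof, from $\cB_{2\eta n}$ alone, of
\begin{equation}\label{eq:c2}
(v^\top\Sigma v)^h\cdot\frac1n\sum_iw_i\ip{x_i^*,v}^2\le\alpha\,(v^\top\Sigma v)^{h+1}.
\end{equation}

The algorithm uses variables $x_i'$, $b_i$ and $\Sigma'=AA^\top$. It requires that $b$ satisfy $\cB_{\eta n}$ and that $(1-b_i)(x_i'-x_i)=0$. It also requires that $(x',\Sigma')$ satisfy \eqref{eq:c1} and admit the proof \eqref{eq:c2}. These last conditions are encoded by auxiliary variables for matrix square roots and for the coefficients of the proof. The clean data show that the system is feasible. The algorithm finds a pseudo-expectation of sufficiently large degree $O(k)$ and outputs $\pE\Sigma'$.

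Fix a vector $v$ with $v^\top\Sigma v=1$, and put $a=v^\top\Sigma'v$. The polynomials $w_i=1-(1-b_i)\mathbf 1[x_i=x_i^*]$ satisfy $\cB_{2\eta n}$ and $(1-w_i)(x_i'-x_i^*)=0$. Let $Q'=\frac1n\sum_iw_i\ip{x_i',v}^2$, and define $Q^*$ likewise from $x^*$. Then
\[
(1-\alpha)a\le\frac1n\sum_i\ip{x_i',v}^2=\frac1n\sum_i\ip{x_i^*,v}^2+Q'-Q^*\le(1+\alpha)a .
\]
By \eqref{eq:c2}, $\pE Q^*\le\alpha$. The right inequality therefore gives $\pE a\ge(1-2\alpha)/(1+\alpha)$.

Multiply the left inequality by $a^h$ and use \eqref{eq:c2} for $(x',\Sigma')$. This gives $(1-2\alpha)\pE a^{h+1}\le(1+\alpha)\pE a^h$. Since $a$ is a sum of squares, Cauchy--Schwarz shows that the ratios $\pE a^{j+1}/\pE a^j$ are nondecreasing in $j$. Hence $\pE a\le(1+\alpha)/(1-2\alpha)$. Together, the two bounds give $|\pE a-1|\le4\alpha$.
\end{proof}

\subsection{Distortion of Random Subspaces}

\begin{proof}[Proof of Corollary~\ref{cor:dist}]
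Let $s=\lfloor c\,nL^{-2}\min\{1,\sqrt{n\ell}/d\}\rfloor$. The algorithm checks that all singular values of $M$ lie in $[\sqrt n/2,2\sqrt n]$ and that $\val_{20\ell}(M,s)\le n/8$. For small $c$, both checks pass with high probability, the second by Theorem~\ref{thm:subg} with $k=2$.

Suppose they pass. Let $y=M^\top v$ for a unit vector $v$, and let $S$ index the $s$ largest coordinates of $y$ in absolute value. Then
\[
n/8\le\|y_{S^c}\|_2^2\le\|y\|_1\|y_{S^c}\|_\infty\le\|y\|_1^2/s .
\]
Since $\|y\|_2\le2\sqrt n$, the distortion is at most $\sqrt{32n/s}$.
\end{proof}

\section{Low-Degree Lower Bounds}\label{sec:lower}

The \emph{degree-$\ell$ advantage} of a distribution $\mathcal P$ against $\mathcal Q=\cN(0,1)^{d\times n}$ is
\[
\mathrm{Adv}_{\le\ell}=\max_{\deg F\le\ell}\frac{\E_{\mathcal P}F}{(\E_{\mathcal Q}F^2)^{1/2}} .
\]
As in \cite{MW,DHPT}, we use the hidden-direction construction of \cite{DKS}. Draw a uniform unit vector $v$. Given $v$, the columns are independent, with law $A$ along $v$ and an independent standard Gaussian component on $v^\perp$.

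Let $h_j=\He_j/\sqrt{j!}$, $a_j=\E_Ah_j$ and $\Phi(\rho)=\sum_ja_j^2\rho^j$. For Gaussian $x$ and unit $v,v'$, we have $\E h_i(\ip{x,v})h_j(\ip{x,v'})=\mathbf 1[i=j]\ip{v,v'}^j$. Expanding the likelihood ratio in Hermite polynomials therefore gives the formula of \cite{MW}:
\begin{equation}\label{eq:adv}
\mathrm{Adv}_{\le\ell}^2=\sum_{j\le\ell}\E\ip{v,v'}^j\cdot[\rho^j]\,\Phi(\rho)^n .
\end{equation}
Here $v'$ is an independent copy of $v$, and $0\le\E\ip{v,v'}^j\le(j/d)^{j/2}$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $c>0$ be small in terms of $k$, and define $\lambda>0$ by $\eta\lambda^2=\frac c2\min\{R_{k-1,\ell},R_{k,\ell}\}$. A Gaussian matrix already has $\SSV_\eta(M)^2/n=\Omega(\eta)$ with high probability, so we may assume $\lambda\ge1$. The hypotheses on $n$ and $\eta$ give
\begin{equation}\label{eq:conds}
\eta\lambda^{2k-2}\le c,\qquad n\eta^2\lambda^{4k}\le c\,\ell\,(d/\ell)^k,\qquad\lambda^2\le c\sqrt{d/\ell}.
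\end{equation}

Let $A$ have density
\[
1-4\eta+4\eta\,e^{-\lambda^2/2}\cosh(\lambda y)-b(y)
\]
with respect to $\cN(0,1)$. Here $b$ is an even polynomial of degree at most $2k-2$ on $[-1,1]$ and is zero elsewhere. We choose it so that, under $\cN(0,1)$, $\E b=0$ and $\E bh_j=4\eta\lambda^j/\sqrt{j!}$ for even $j$ with $2\le j\le2k-2$. This linear system has a positive definite Gram matrix depending only on $k$. So $b$ exists and $\|b\|_\infty\lesssim\eta\lambda^{2k-2}$.

By \eqref{eq:conds}, $1-4\eta-b\ge0$. Hence $A$ is a probability distribution that dominates $2\eta\,\cN(\lambda,1)+2\eta\,\cN(-\lambda,1)$. It gives mass at least $2\eta$ to $\{|y|\ge\lambda\}$. Since $\eta n\ge\sqrt n$, with high probability $\SSV_\eta(M)^2\ge\lfloor\eta n\rfloor\lambda^2$.

By construction, $a_j=0$ for $0<j<2k$. For $j\ge2k$ we have $|a_j|\le4\eta\lambda^j+\|b\|_\infty\lesssim\eta\lambda^j$. For $1\le j\le\ell$, put $\rho_j=4\sqrt{j/d}$. By \eqref{eq:conds}, $\lambda^2\rho_j\le1/2$, and so
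\[
n\,(\Phi(\rho_j)-1)\lesssim n\eta^2\lambda^{4k}(j/d)^k\le c\,\ell\,(j/\ell)^k\le cj .
\]
For small $c$ this gives $\Phi(\rho_j)^n\le2^j$. The coefficients of $\Phi$ are nonnegative, so $[\rho^j]\Phi(\rho)^n\le2^j\rho_j^{-j}$. The $j$th term of \eqref{eq:adv} is thus at most $2^{-j}$, and $\mathrm{Adv}_{\le\ell}^2\le2$.
\end{proof}

\end{document}
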